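# The optimal matrix–vector complexity of eigenvalue minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_1,\dots,A_m$ be symmetric matrices of norm at most one. Minimizing $\lambda_{\max}(\sum_i y_iA_i)$ over the simplex is the normal form of bounded semidefinite programming. We solve it to accuracy $\varepsilon$ with $\widetilde O(\varepsilon^{-3/2})$ matrix–vector products. This improves the best known dimension-free bound, $\widetilde O(\varepsilon^{-5/2})$, and the corresponding running time, by a factor $1/\varepsilon$. We also prove that every randomized algorithm needs $\Omega(\varepsilon^{-3/2})$ products. When the simplex is replaced by the Euclidean ball, we show that the complexity is $\widetilde\Theta(\varepsilon^{-5/2})$.

## 1. Introduction

For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ denote the operator, Frobenius and trace norms. Let $\Delta_m$ be the probability simplex, and let $\mathcal X$ be the set of positive semidefinite $n\times n$ matrices of trace one. Given real symmetric $A_i$ with $\|A_i\|\le1$, write $A(y)=\sum_i y_iA_i$ and consider
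$$
\min_{y\in\Delta_m}\lambda_{\max}(A(y))=\max_{X\in\mathcal X}\min_i\langle A_i,X\rangle. \tag{P}
$$

A *query* returns either $A(h)v$ or $(u^TA_iv)_{i\le m}$, for vectors $h,u,v$ chosen by the algorithm. Let $N=n+m+\sum_i\mathrm{nnz}(A_i)$. Let $N_\cup\le N$ be the number of positions at which one of $I,A_1,\dots,A_m$ is nonzero. Running times count exact real operations, including scalar $\exp$ and $\log$. The notation $\widetilde O$ hides powers of $\log(2mn/(\varepsilon\delta))$, where $\delta$ is the failure probability.

### The question

Subgradient methods take $\widetilde O(\varepsilon^{-2})$ steps. Each step needs one approximate leading eigenvector, which the Lanczos method finds with $\widetilde O(\varepsilon^{-1/2})$ queries. Smoothing [2] and mirror-prox [3] take only $\widetilde O(\varepsilon^{-1})$ steps, but each step needs a full matrix exponential.

D'Aspremont [1] sought both advantages at once. He showed that smoothing tolerates a gradient built from the leading eigenvectors only. The number of eigenvectors required depends on the spectra of the iterates and can be of order $n$, and he left its prediction open. We determine whether the two advantages can be combined on every instance.

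### Previous results

Sketching the exponential gives dimension-free query bounds [4]. The best one known is $\widetilde O(\varepsilon^{-5/2})$, the same as for the subgradient method. Baes, Bürgisser and Nemirovski [5] obtain it with $\widetilde O(1/\varepsilon)$ sketches of rank $\widetilde O(1/\varepsilon)$. Allen-Zhu and Li [6] and Carmon, Duchi, Sidford and Tian [7] use $\widetilde O(\varepsilon^{-2})$ sketches of constant rank. The running time in [7] is
$$\widetilde O(N\varepsilon^{-2}+N_\cup\varepsilon^{-5/2}).$$
The recent comparison in [8, Table 1] still lists $\varepsilon^{-5/2}$ as the best accuracy dependence among solvers that are at most nearly linear in the input size. Sublinear-time solvers such as [8] depend more heavily on $\varepsilon$. Interior-point and cutting-plane methods have larger polynomial dependence on the dimensions.

Diagonal instances of (P) are zero-sum games. They can be solved with $\widetilde O(\varepsilon^{-2/3})$ queries [9], which is optimal for deterministic algorithms [10]; see [11] for randomized ones. I know of no larger lower bound for (P). For the related problems of finding leading $k$-dimensional eigenspaces or rank-$k$ approximations, lower bounds of order $k/\sqrt\varepsilon$ are known [12, 13].

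### New results

**Theorem 1.** For $\varepsilon,\delta\in(0,1)$, a randomized algorithm returns $\bar y\in\Delta_m$ and $\widehat X\in\mathcal X$ such that, with probability at least $1-\delta$,
$$\lambda_{\max}(A(\bar y))-\min_i\langle A_i,\widehat X\rangle\le\varepsilon .$$
It makes $\widetilde O(\varepsilon^{-3/2})$ queries and runs in time $\widetilde O(N\varepsilon^{-1}+N_\cup\varepsilon^{-3/2})$.

The matrix $\widehat X$ is returned implicitly, as a normalized sum of $\widetilde O(1/\varepsilon)$ exponentials of explicit linear combinations of $I,A_1,\dots,A_m$. The time bound uses matrix multiplication with any exponent $\omega\le5/2$. With classical multiplication, add $\widetilde O(n\varepsilon^{-2})$.

The algorithm takes $\widetilde O(1/\varepsilon)$ steps, and the average step costs as much as polylogarithmically many Lanczos runs. Thus the goal of [1] is attainable for (P) with no spectral assumption.

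Theorem 1 also solves any feasible program $\max\{\langle C,X\rangle:\langle C_i,X\rangle\le b_i,\ X\in\mathcal X\}$ with $\|C\|,\|C_i\|,|b_i|\le 1$, up to error $O(\varepsilon)$ in the objective and constraints. Apply it to the matrices $(b_iI-C_i)/2$ and $(C-\alpha I)/2$, estimate $\lambda_{\max}(A(\bar y))$ by Lanczos, and bisect on $\alpha$.

**Theorem 2.** There is $c>0$ such that the following hold for all sufficiently small $\varepsilon$.

1. Every randomized algorithm that finds an $\varepsilon$-optimal $y$ for each instance of (P) with probability at least $2/3$ needs $c\varepsilon^{-3/2}$ queries in the worst case. This holds already for $n=O(\varepsilon^{-3/2})$ and $m=O(\varepsilon^{-2})$.
2. Consider $\min_{\|y\|_2\le1}\lambda_{\max}(C+A(y))$, where $\|C\|\le1$ and $\|A(y)\|\le\|y\|_2$. The same task needs $c\varepsilon^{-5/2}$ products with $C$, even if $A$ is known. This holds already for $n=O(\varepsilon^{-5/2})$ and $m=O(\varepsilon^{-4})$.

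By part 1, Theorem 1 is optimal up to logarithms, and semidefinite games are polynomially harder than zero-sum games. Part 2 concerns the problem in [1, §3.3]. In high dimension, the subgradient method with Lanczos is already optimal for it up to logarithms.

### Ideas and credit

Hutch++ [14] estimates the trace of a matrix $M$ to accuracy $\|M\|_1/k$ with about $k$ products. Dynamic trace estimation [15, 16] applies such estimators to differences along a slowly changing sequence, and [16] arranges the differences in a binary tree.

To obtain a sequence that moves slowly at every time scale, we regularize a Chambolle–Pock iteration [17] toward one anchor per dyadic scale. This is a variant of the prox multi-point idea of Karmarkar, O'Carroll and Sidford [9].

The key new step is Lemma 4. An estimate made with about $2^j$ probes can be reused for $2^j$ steps, because the scale-$j$ anchors absorb its error. Each scale then costs $\widetilde O(1/\varepsilon)$ probes in total. Unlike in [1], individual gradients need not be $\varepsilon$-accurate.

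The lower bound starts from the Wishart conditioning argument of Braverman, Hazan, Simchowitz and Woodworth [18], which is also used in [13]. We add a determinant potential, which shows that a Schur complement stays hidden. We then build an instance whose solution reveals that Schur complement.

## 2. The algorithm

### 2.1 Setup

Choose an integer $\Lambda=O(\log(2mn/(\varepsilon\delta)))$, and let $T=2^J$ be the least power of two with $T\ge10^6\Lambda^4/\varepsilon$. With a large enough constant in $\Lambda$,
$$\Lambda\ge\log n+2\log m+1,\qquad \Lambda\ge J+1,\qquad 12mTe^{-\Lambda}\le\delta .$$
Set
$$\rho=64\Lambda^2,\qquad \eta=\frac1{4000\rho},\qquad w_j=2^{-j},\qquad w=\sum_{j=0}^Jw_j .$$

To avoid normalizing exponentials, we give the trace constraint a multiplier $s$. Put $A_0=-I$ and $U=[-1,1]\times\Delta_m$. For $u=(s,y)\in\mathbb R^{m+1}$ define
$$B(u)=A(y)-sI,\qquad B^*(X)=(\langle A_i,X\rangle)_{i=0}^m,\qquad L(u,X)=s+\langle B(u),X\rangle .$$
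Then $\|B(u)\|\le\|u\|_1$. The polytope $U$ has $2m$ vertices and $\ell_1$-diameter at most $4$.

We use the Bregman divergences
$$V(u,u')=(s-s')^2+2\,\mathrm{KL}(y\|y'),\qquad D(X,Y)=\operatorname{tr}(X\log X-X\log Y-X+Y).$$
For $u,u'\in U$, and for $X\succeq0$, $Y\succ0$ of trace at most $2\rho$,
$$V(u,u')\ge\tfrac12\|u-u'\|_1^2,\qquad D(X,Y)\ge\frac{\|X-Y\|_1^2}{4\rho}. \tag{1}$$
The first bound follows from Pinsker's inequality. For the second, Hölder's inequality bounds the Hessian form of $\operatorname{tr}\exp$ at $\log Z$:
$$\int_0^1\operatorname{tr}(Z^\alpha HZ^{1-\alpha}H)\,d\alpha\le\|H\|^2\operatorname{tr}Z .$$
The inverse form is the Hessian of $\operatorname{tr}(Z\log Z-Z)$, which is therefore at least $\|\cdot\|_1^2/\operatorname{tr}Z$. Integrating from $Y$ to $X$ gives (1).

### 2.2 The estimator

The following is a simultaneous version of Hutch++.

**Lemma 3.** Let $M$ be symmetric and $1\le k\le T$. Using $O(k\Lambda)$ products with $M$ and $O(k\Lambda)$ queries of the second kind, one can compute a vector $\mathrm{Est}(M,k)$ whose error $\xi=B^*(M)-\mathrm{Est}(M,k)$ satisfies:

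- (a) $\mathbb E\xi=0$, and $(\mathbb E\xi_i^2)^{1/2}\le16\|M\|_1/k$ for each $i$;
- (b) $\|\xi\|_\infty\le16\|M\|_1/k$ with probability at least $1-5me^{-\Lambda}$.

*Proof.* Draw $\Lambda$ independent standard Gaussian matrices $\Omega$ of size $n\times(2k+3)$. Let $\Pi$ be the orthogonal projector onto the sum of the ranges of the matrices $M\Omega$, and let $R=(I-\Pi)M$. With fresh standard Gaussian vectors $z_l$, return
$$B^*\Big(\Pi M+\frac1{k\Lambda}\sum_{l=1}^{k\Lambda}Rz_lz_l^T\Big).$$
The argument is a sum of $O(k\Lambda)$ rank-one matrices, computable with $O(k\Lambda)$ products with $M$. Its mean given $\Pi$ is $M$.

By [19, Theorem 10.5], a Gaussian sketch with $r+p$ columns, where $r,p\ge2$, leaves expected Frobenius residual at most
$$\Big(1+\frac r{p-1}\Big)^{1/2}\Big(\sum_{i>r}\sigma_i(M)^2\Big)^{1/2}.$$
(If $r+p>n$, the residual is zero.) For $r=k+1$ and $p=k+2$, this is at most $\sqrt{2/k}\,\|M\|_1$. Since $\sqrt2/4<1/e$, Markov's inequality and independence give
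$$\|R\|_F\le4\|M\|_1/\sqrt k\quad\text{with probability at least }1-e^{-\Lambda}.$$
Always $\|R\|_F\le\|M\|_1$, and $e^{-\Lambda}\le1/k$. Hence $\mathbb E\|R\|_F^2\le17\|M\|_1^2/k$.

Given $\Pi$, we have $\xi_i=\operatorname{tr}H-z^THz$. Here $z$ is standard Gaussian, and $H$ is block diagonal with $k\Lambda$ copies of the symmetric part of $A_iR/(k\Lambda)$. The conditional variance is $2\|H\|_F^2\le2\|R\|_F^2/(k\Lambda)$, which gives (a).

The standard Gaussian chaos bound (the proof of [20, Lemma 1], which applies to weights of either sign) shows that, with probability at least $1-2e^{-\Lambda}$,
$$|\xi_i|\le2\|H\|_F\sqrt\Lambda+2\|H\|\Lambda\le4\|R\|_F/\sqrt k .$$
A union bound gives (b). ∎

### 2.3 The iteration

Start from $X_0=I/n$ and $u_{-1}=u_0=(0,\mathbf 1/m)$. For $0\le j\le J$, split $\{1,\dots,T\}$ into consecutive *level-$j$ blocks* of length $2^j$.

The *anchors* $(v_t^j,Y_t^j)$ are constant on each level-$j$ block. On the first block they equal $(u_0,X_0)$. On each later block they are the following averages of the iterates in the preceding level-$j$ block:

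- $\log Y_t^j$ is the mean of the matrices $\log X_{t'}$;
- the $s$-part of $v_t^j$ is the mean of the $s_{t'}$;
- the $y$-part of $v_t^j$ is the normalized entrywise geometric mean of the $y_{t'}$.

In particular, $(v_t^0,Y_t^0)=(u_{t-1},X_{t-1})$ and $Y_t^J=X_0$.

Fix a polynomial $p$ with $|p(x)-e^x|\le1/(nT)$ on $[-T,\log2\rho]$. Degree $\widetilde O(\sqrt T)$ suffices [21, Theorem 4.1], and a Chebyshev interpolant will do. For $Z\succ0$, write $\widetilde Z=p(\log Z)$.

**Algorithm.** For $t=1,\dots,T$:

1. Define $X_t$ by
$$w\log X_t=\sum_{j=0}^Jw_j\log Y_t^j+\eta B(2u_{t-1}-u_{t-2}).$$
2. Write $\widetilde X_t=\sum_{j=0}^JM_t^j$, where
$$M_t^0=\widetilde X_t-\widetilde Y_t^1,\qquad M_t^j=\widetilde Y_t^j-\widetilde Y_t^{j+1}\quad(0<j<J),\qquad M_t^J=\widetilde Y_t^J .$$
Each $M_t^j$ is constant on level-$j$ blocks. If $t$ begins a level-$j$ block, compute $g_t^j=\mathrm{Est}(M_t^j,2^j)$ with fresh randomness. Otherwise keep $g_t^j=g_{t-1}^j$. Set $g_t=\sum_jg_t^j$.
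3. Set
$$u_t=\arg\min_{u=(s,y)\in U}\Big\{\eta\big(s+\langle g_t,u\rangle\big)+\sum_{j=0}^Jw_jV(u,v_t^j)\Big\}.$$

Return $\bar y=\frac1T\sum_ty_t$ and $\widehat X=\sum_tX_t/\sum_t\operatorname{tr}X_t$.

No exponential is ever formed. By induction, the logarithm of each iterate and anchor up to time $t$ equals $B(h)$ for some $h$ with $\|h\|_1\le\log n+6\eta t\le T$. We store only $h$. It follows that every iterate or anchor $Z$ satisfies
$$\operatorname{tr}Z\le2\rho\quad\Longrightarrow\quad\|\widetilde Z-Z\|_1\le1/T. \tag{2}$$

## 3. Proof of Theorem 1

Call a time $\tau\le T$ *regular* if $\operatorname{tr}X_t\le2\rho$ for all $t\le\tau$. Since $\operatorname{tr}\exp$ is convex, the anchors up to a regular time also have trace at most $2\rho$. Define
$$a_\tau=\sum_{t\le\tau}\sum_jw_j\|X_t-Y_t^j\|_1^2,\qquad b_\tau=\sum_{t\le\tau}\sum_jw_j\|u_t-v_t^j\|_1^2 .$$

### 3.1 Movement controls the gradient error

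**Lemma 4.** With probability at least $1-\delta$, for every regular $\tau$ and every $u\in U$,
$$\sum_{t\le\tau}\langle B^*(X_t)-g_t,\;u_t-u\rangle\le864a_\tau+8b_\tau+350\Lambda^2 .$$

*Proof.* Let $\xi_t^j=B^*(M_t^j)-g_t^j$. We first define the good event, without reference to regularity.

There are fewer than $2T$ calls to Est. Outside an event of probability $10mTe^{-\Lambda}$, Lemma 3(b) therefore gives
$$\|\xi_t^j\|_\infty\le16w_j\|M_t^j\|_1\quad\text{for all }t,j. \tag{3}$$

Fix a level $j$ and a vertex $u$ of $U$. Let $M_r,\xi_r,v_r$ be the values of $M_t^j,\xi_t^j,v_t^j$ on the $r$-th level-$j$ block, and put
$$\zeta_r=2^j\langle\xi_r,v_r-u\rangle/64 .$$
Both $M_r$ and $v_r$ are determined before the call that produces $\xi_r$. Let $\mathbb E_r$ denote expectation conditional on everything before that call. Lemma 3(a) and Minkowski's inequality give $\mathbb E_r\zeta_r=0$ and $\mathbb E_r\zeta_r^2\le\|M_r\|_1^2$.

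We use a standard self-normalized martingale bound. Since $e^{x-x^2/2}\le1+x+x^2/2$ for all real $x$, the sequence
$$\exp\sum_{r\le q}\big(\zeta_r-\tfrac12\zeta_r^2-\tfrac12\mathbb E_r\zeta_r^2\big)$$
is a nonnegative supermartingale in $q$. The probability that it ever exceeds $e^\Lambda$ is at most $e^{-\Lambda}$. Under (3) we also have $\zeta_r^2\le\|M_r\|_1^2$.

Take a union bound over the $2m(J+1)\le2mT$ pairs $(j,u)$. With probability at least $1-\delta$, both (3) and
$$\sum_{r\le q}\zeta_r\le\Lambda+\sum_{r\le q}\|M_r\|_1^2 \tag{4}$$
hold for all $j$, $q$ and vertices $u$. The left side of (4) is affine in $u$, so (4) extends to all $u\in U$.

Work on this event and let $\tau$ be regular. Put
$$c_\tau=\sum_{t\le\tau}\sum_jw_j\|M_t^j\|_1^2 .$$
If the tildes were removed from the definition of $M_t^j$, this sum would be at most $1+6a_\tau$. Indeed, level $J$ would contribute at most $1$, and for the other levels we use $w_j=2w_{j+1}$ and
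$$\|Y_t^j-Y_t^{j+1}\|_1^2\le2\|X_t-Y_t^j\|_1^2+2\|X_t-Y_t^{j+1}\|_1^2 .$$
By (2), the tildes change each norm by at most $2/T$. Hence
$$c_\tau\le2(1+6a_\tau)+16/T\le3+12a_\tau. \tag{5}$$

Now split the sum in the lemma as
$$\sum_{t\le\tau}\langle B^*(X_t-\widetilde X_t),u_t-u\rangle+\sum_{t\le\tau}\sum_j\langle\xi_t^j,u_t-v_t^j\rangle+\sum_j\sum_{t\le\tau}\langle\xi_t^j,v_t^j-u\rangle .$$
The first term is at most $4$ by (2). The second is at most $8c_\tau+8b_\tau$ by (3).

In the third term, fix $j$. The complete blocks contribute $64\sum_r\zeta_r$, which (4) bounds. By (3), a final incomplete block with $\ell<2^j$ steps and matrix $M$ contributes at most
$$64\ell w_j\|M\|_1\le64\big(\ell w_j\|M\|_1^2+1\big).$$
Summing over $j$, the third term is at most $64c_\tau+64(J+1)(\Lambda+1)\le64c_\tau+128\Lambda^2$.

The total is at most $72c_\tau+8b_\tau+128\Lambda^2+4$, and (5) finishes the proof. ∎

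### 3.2 The anchors absorb the movement

**Lemma 5.** On the event of Lemma 4, for every regular $\tau$, $u\in U$ and $X\in\mathcal X$,
$$\eta\sum_{t\le\tau}\big[L(u_t,X)-L(u,X_t)\big]+\frac{\|X-X_\tau\|_1^2}{8\rho}\le2\Lambda^2. \tag{6}$$

*Proof.* Put $d_t=u_t-u_{t-1}$, so $d_0=0$. The three-point property of Bregman divergences, applied to steps 1 and 3, gives
$$\eta\langle B(u_{t-1}+d_{t-1}),X-X_t\rangle=\sum_jw_j\big[D(X,Y_t^j)-D(X,X_t)-D(X_t,Y_t^j)\big],$$
$$\eta\big(s_t-s+\langle g_t,u_t-u\rangle\big)\le\sum_jw_j\big[V(u,v_t^j)-V(u,u_t)-V(u_t,v_t^j)\big].$$
The quantity $\eta[L(u_t,X)-L(u,X_t)]$ equals the sum of these two left sides, plus
$$\eta\langle B(d_t-d_{t-1}),X-X_t\rangle+\eta\langle B^*(X_t)-g_t,u_t-u\rangle. \tag{7}$$

The function $D(X,Y)$ is convex in $\log Y$. So, after the first block, $D(X,Y_t^j)$ is at most the mean of $D(X,X_{t'})$ over the preceding level-$j$ block. The same holds for $V$, because the entries of a geometric mean of probability vectors sum to at most one. Each level therefore telescopes block by block:
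$$\sum_{t\le\tau}w_j\big[D(X,Y_t^j)-D(X,X_t)\big]\le D(X,X_0),$$
and likewise for $V$. At level $0$ we keep the extra term $-D(X,X_\tau)$. Also,
$$D(X,X_0)+V(u,u_0)\le\log n+1+2\log m\le\Lambda .$$
The initial terms of all $J+1$ levels thus total at most $\Lambda^2$.

For the first term of (7), summation by parts gives
$$\sum_{t\le\tau}\langle B(d_t-d_{t-1}),X-X_t\rangle=\langle B(d_\tau),X-X_\tau\rangle+\sum_{t\le\tau}\langle B(d_{t-1}),X_t-X_{t-1}\rangle .$$
Using the level-$0$ terms of $a_\tau$ and $b_\tau$, this is at most $\frac12(\|X-X_\tau\|_1^2+a_\tau+b_\tau)$.

Combining these bounds with (1) and Lemma 4,
$$
\begin{aligned}
&\eta\sum_{t\le\tau}[L(u_t,X)-L(u,X_t)]+\frac{\|X-X_\tau\|_1^2+a_\tau}{4\rho}+\frac{b_\tau}2\\
&\qquad\le\Lambda^2+\eta\Big(\tfrac12\|X-X_\tau\|_1^2+865a_\tau+9b_\tau+350\Lambda^2\Big).
\end{aligned}
$$
Since $\eta=1/(4000\rho)$, this implies (6). ∎

### 3.3 Every time is regular

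We stay on the event of Lemma 4. Let $y^*,X^*$ be optimal in (P), with value $s^*\in[-1,1]$, and put $u^*=(s^*,y^*)$. For all $u\in U$ and $X\succeq0$,
$$L(u,X^*)\ge s^*\ge L(u^*,X).$$

We show by induction that $\operatorname{tr}X_t\le\rho$. Suppose this holds for all $t<\tau$. The function $\operatorname{tr}\exp$ is convex and monotone, and $\|2u_{\tau-1}-u_{\tau-2}\|_1\le6$. Step 1 therefore gives $\operatorname{tr}X_\tau\le e^{6\eta}\rho\le2\rho$, so $\tau$ is regular.

Apply (6) at $(u^*,X^*)$, where every summand is nonnegative. It gives
$$\|X^*-X_\tau\|_1\le4\Lambda\sqrt\rho=\rho/2 .$$
Hence $\operatorname{tr}X_\tau\le1+\rho/2\le\rho$, which completes the induction.

### 3.4 Accuracy

Let $\bar u,\bar X$ be the averages of the iterates. Since $L$ is affine in each argument, (6) at $\tau=T$ gives
$$L(\bar u,X)-L(u,\bar X)\le\frac{2\Lambda^2}{\eta T}=\frac{512000\,\Lambda^4}{T}\le\varepsilon$$
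for all $u\in U$ and $X\in\mathcal X$.

The maximum of $L(\bar u,X)$ over $\mathcal X$ is $\lambda_{\max}(A(\bar y))$. For $u=(\langle A_i,\widehat X\rangle,e_i)\in U$, we have $L(u,\bar X)=\langle A_i,\widehat X\rangle$. This proves the accuracy claim.

### 3.5 Cost

Level $j$ makes $T/2^j$ calls to Est, and each uses $O(2^j\Lambda)$ products with $M_t^j$. In total there are $\widetilde O(T)$ such products and $\widetilde O(T)$ queries of the second kind. A product with $M_t^j$ takes at most $2\deg p$ queries. The query count is therefore $\widetilde O(T^{3/2})=\widetilde O(\varepsilon^{-3/2})$.

The running time has four parts.

- Each call assembles at most two sparse matrices $B(h)$, in time $O(N)$. A query of the second kind also takes time $O(N)$. These total $\widetilde O(NT)$.
- A product with an assembled $B(h)$ takes time $O(N_\cup)$. These total $\widetilde O(N_\cup T^{3/2})$.
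- Step 3 is a clipped scalar update and a softmax. Together with the anchors, it takes $O(mJ)$ operations per iteration.
- In Est, write $\Pi=Z(Z^TZ)^{-1}Z^T$, where $Z$ is a column basis of the sketch. Finding $Z$ by fast elimination [22] and applying $\Pi$ take $O(n(k\Lambda)^{\omega-1})$ operations. These total $\widetilde O(nT^{\omega-1})$.

Since $n\le N_\cup$ and $\omega\le5/2$, Theorem 1 follows. ∎

## 4. Proof of Theorem 2

Let $\mathcal W_n(\nu)$ be the law of $G^TG$, where $G$ is a $\nu\times n$ standard Gaussian matrix. We use four standard facts. See [23, Chapter 3] for (W1)–(W3) and [24] for (W4).

**(W1)** The law $\mathcal W_n(\nu)$ is orthogonally invariant. It is the law of
$$\begin{pmatrix}a&\sqrt a\,g^T\\ \sqrt a\,g&gg^T+W'\end{pmatrix},$$
where $a\sim\chi^2_\nu$, $g\sim N(0,I_{n-1})$ and $W'\sim\mathcal W_{n-1}(\nu-1)$ are independent.

**(W2)** If $W\sim\mathcal W_n(\nu)$ with $\nu\ge n$, and $O$ is a fixed matrix with $k$ orthonormal columns, then $(O^TW^{-1}O)^{-1}\sim\mathcal W_k(\nu-n+k)$.

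**(W3)** If $Z\sim\mathcal W_k(2k)$, the upper-triangular entries of $Z^{-1}$ have density
$$\frac{(\det M)^{-(3k+1)/2}\exp(-\operatorname{tr}M^{-1}/2)}{2^{k^2}\pi^{k(k-1)/4}\prod_{i=0}^{k-1}\Gamma(k-i/2)},\qquad M\succ0 .$$

**(W4)** For $\nu\ge n$, all singular values of $G$ lie within $\sqrt n+x$ of $\sqrt\nu$, with probability at least $1-2e^{-x^2/2}$.

Throughout this section, $n\ge4k+16$ and $W=G^TG\sim\mathcal W_n(n+k)$. Partition $W$ after its first $k$ coordinates, and let
$$S=W_{11}-W_{12}W_{22}^{-1}W_{21}.$$
Then $S^{-1}$ is the leading $k\times k$ block of $W^{-1}$, so $S\sim\mathcal W_k(2k)$ by (W2). By (W4), with probability tending to one as $k\to\infty$,
$$(k/10)I\preceq S\preceq6kI. \tag{8}$$

### 4.1 The Schur complement stays hidden

**Lemma 6.** There is an absolute constant $\gamma\in(0,1)$ with the following property. For all large $k$, any algorithm that makes at most $n/2$ adaptive products with $W$ and outputs a matrix $\widehat S$ satisfies
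$$\Pr\big(\|\widehat S-S\|_1\le\gamma k^2\big)\le1/10 .$$

*Proof.* Fix the algorithm's random seed. We may assume that it makes exactly $q=\lfloor n/2\rfloor$ products.

*Step 1: the conditional law.* We reveal information in stages. After $t$ products we will have
$$W=L_t+O_tW_tO_t^T,\qquad S^{-1}=P_t+F_t^TW_t^{-1}F_t .$$
Here $L_t,O_t,P_t,F_t$ are determined by the revealed information, and $W_t\sim\mathcal W_{n-t}(n+k-t)$ is independent of it. Initially $L_0=0$, $O_0=I$, $P_0=0$, and $F_0$ consists of the first $k$ columns of $I$.

To answer a product $Wv$, it suffices to reveal $W_tx$ for a unit vector $x$ parallel to $O_t^Tv$. If $O_t^Tv=0$, take $x$ arbitrary. Rotate coordinates so that $x=e_1$, absorbing the rotation into $O_t$ and $F_t$. In the notation of (W1), this reveals exactly $(a,g)$, and we take $W_{t+1}=W'$.

Let $f^T$ be the first row of $F_t$, and let $F'$ consist of the other rows. Block inversion gives the required form with
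$$P_{t+1}=P_t+ff^T/a,\qquad F_{t+1}=F'-gf^T/\sqrt a .$$

*Step 2: a determinant potential.* Put $\Sigma_t=F_t^TF_t$ and $\ell=n-t-k$. For $t<q$ we have $\ell-4\ge n/4$. We claim that $\Sigma_{t+1}$ is almost surely invertible if $\Sigma_t$ is, and that, conditionally on the past,
$$\mathbb E\,\frac{\det\Sigma_t}{\det\Sigma_{t+1}}\le\frac{n+k-t}{\ell-4}\le1+\frac{8k+16}{n}. \tag{9}$$

The ratio of determinants does not change if $F_t$ is multiplied on the right by an invertible matrix. So assume $\Sigma_t=I$ and $f=\phi e_1$ with $0\le\phi\le1$. If $\phi=0$, the ratio is one.

Suppose $\phi>0$. The last $k-1$ columns of $F'$ are orthonormal, and the update leaves them unchanged. The first column $c$ lies in their $\ell$-dimensional orthogonal complement and has $\|c\|_2^2=1-\phi^2$. Let $g'$ be the projection of $g$ onto that complement. Then
$$\det\Sigma_{t+1}=\|c-\phi g'/\sqrt a\|_2^2 .$$
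Given $a$, this is $\phi^2/a$ times a noncentral chi-square variable $\chi^2_\ell(\lambda)$, where $\lambda=a(1-\phi^2)/\phi^2$.

Let $Q$ be Poisson with mean $\lambda/2$. The Poisson mixture representation gives $\mathbb E[1/\chi^2_\ell(\lambda)]=\mathbb E[1/(\ell-2+2Q)]$. Shifting the Poisson index,
$$(\ell-4+\lambda)\,\mathbb E\frac1{\ell-2+2Q}=\mathbb E\frac{\ell-4}{\ell-2+2Q}+\mathbb E\frac{2Q}{\ell-4+2Q}\le1 .$$
Together with convexity of $1/x$, this yields
$$\mathbb E\Big[\frac1{\det\Sigma_{t+1}}\Bigm|a\Big]\le\frac1{1-\phi^2+\phi^2(\ell-4)/a}\le1-\phi^2+\frac{\phi^2a}{\ell-4}.$$
Since $\mathbb Ea=n+k-t$, (9) follows.

Iterating (9) gives $\mathbb E[1/\det\Sigma_q]\le e^{4k+8}$. Thus $\det\Sigma_q\ge e^{-5k}$ with probability at least $1-e^{8-k}$.

*Step 3: a volume bound.* Put $d=k(k+1)/2$. Below, $C_1$ and $C_2$ are absolute constants. By (W2), the conditional law of $S^{-1}$ after $q$ products is that of
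$$P_q+\Sigma_q^{1/2}Z^{-1}\Sigma_q^{1/2},\qquad Z\sim\mathcal W_k(2k).$$

The numerator in (W3) is at most $(3k+1)^{k(3k+1)/2}$. By Stirling's formula, the logarithm of the denominator is $\frac34k^2\log k+O(k^2)$. So the density of $Z^{-1}$ is at most $(C_1k^{3/2})^d$.

Congruence by $\Sigma_q^{1/2}$ has Jacobian $(\det\Sigma_q)^{(k+1)/2}$. When $\det\Sigma_q\ge e^{-5k}$, the conditional density of $S^{-1}$ is therefore at most $(e^5C_1k^{3/2})^d$.

Suppose $S'$ and $S''$ both satisfy (8) and lie within $\gamma k^2$ of $\widehat S$ in trace norm. Then $\|S'-S''\|_F^2\le2\gamma k^2\cdot6k$, so
$$\|S'^{-1}-S''^{-1}\|_F\le(10/k)^2\|S'-S''\|_F\le350\sqrt{\gamma/k}.$$
The inverses of all such matrices lie in a ball of this radius in $\mathbb R^d$. That ball has volume at most $(C_2\sqrt\gamma\,k^{-3/2})^d$. The probability in the lemma is thus at most
$$\Pr(\text{(8) fails})+e^{8-k}+(e^5C_1C_2\sqrt\gamma)^d .$$
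Choose $\gamma$ so that $e^5C_1C_2\sqrt\gamma\le1/2$, and take $k$ large. ∎

### 4.2 Eigenvalue minimization reveals the Schur complement

Let $R=W_{22}^{-1}W_{21}$ and $\bar s=\operatorname{tr}S/k^2$. There is an absolute constant $C_0\ge1$ such that, for large $k$, the following hold together with (8) with probability at least $0.9$:
$$\|W\|\le9n,\qquad|\bar s-2|\le\frac\gamma4,\qquad W_{22}\succeq\frac{k^2}{C_0n}I,\qquad\|R\|^2\le\frac{C_0n}k. \tag{10}$$

The first bound follows from (W4), and the second from $\operatorname{tr}S\sim\chi^2_{2k^2}$. For the other two, write $G=(G_1\ G_2)$. Then $\|W_{22}^{-1}\|=\|G_2^\dagger\|^2$ and $R=G_2^\dagger G_1$. By [19, Propositions 10.1 and 10.2],
$$\mathbb E\|G_2^\dagger\|\le\frac{e\sqrt{n+k}}{2k},\qquad\mathbb E\|G_2^\dagger\|_F^2=\frac{n-k}{2k-1},\qquad\mathbb E\|R\|\le\sqrt k\,\mathbb E\|G_2^\dagger\|+\mathbb E\|G_2^\dagger\|_F .$$
Markov's inequality now gives (10).

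Define
$$\theta=\frac\gamma{48},\qquad\beta^2=\frac{\theta k}{C_0n},\qquad h=\frac{\theta k^2}{9C_0n^2},\qquad K=\frac1{9n}\begin{pmatrix}\beta^2W_{11}&\beta W_{12}\\\beta W_{21}&W_{22}\end{pmatrix}.$$
Under (10), $\|K\|\le1$. A product with $K$ can be simulated by one product with $W$. For a traceless symmetric $k\times k$ matrix $Y$, put
$$\psi(Y)=\lambda_{\min}\big(K-(Y\oplus0)\big),\qquad Y^*=h(S/k-\bar sI).$$

**Lemma 7.** Assume (8) and (10). Then $Y^*$ is traceless and $\|Y^*\|\le6h$. If $Y$ is traceless and $\psi(Y)\ge\psi(Y^*)-\gamma h/8$, then
$$\|S-k(Y/h+2I)\|_1\le\gamma k^2 .$$

*Proof.* The first two claims follow from the definition and (8). For $x=(x_1,x_2)$, put $z=x_2+\beta Rx_1$. Completing the square gives
$$x^T\big(K-(Y\oplus0)\big)x=x_1^T(hS/k-Y)x_1+\frac{z^TW_{22}z}{9n}. \tag{11}$$
By (10), the last term is at least $(h/\theta)\|z\|_2^2\ge2h\bar s\|z\|_2^2$. Also $\beta^2\|R\|^2\le\theta$, so
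$$\|x\|_2^2\le(1+2\theta)\|x_1\|_2^2+2\|z\|_2^2 .$$
Taking $Y=Y^*$ in (11), and using $\bar s\le3$, we get
$$\psi(Y^*)\ge\frac{h\bar s}{1+2\theta}\ge h(\bar s-\gamma/8).$$

Hence $\psi(Y)\ge h(\bar s-\gamma/4)>0$. Apply (11) to vectors with $z=0$, and use $\|x\|_2\ge\|x_1\|_2$. This shows that
$$S/k-Y/h-(\bar s-\gamma/4)I\succeq0 .$$
Since $Y$ is traceless, this matrix has trace $k\gamma/4$, which is also its trace norm. Finally, $|\bar s-\gamma/4-2|\le\gamma/2$, so $\|S/k-Y/h-2I\|_1\le3k\gamma/4$. ∎

### 4.3 The hard instances

Put $h_0=16\varepsilon/\gamma$. With $k$ as specified below, take
$$n=\Big\lfloor k\sqrt{\theta/(9C_0h_0)}\Big\rfloor=\Theta(k/\sqrt\varepsilon).$$
For small $\varepsilon$, we have $n\ge4k+16$ and $h_0\le h\le2h_0$. In particular, $2\varepsilon\le\gamma h/8$. Under (8) and (10), $\|Y^*\|\le12h_0$.

**The simplex.** Let $k$ be the largest power of two not exceeding $1/(12h_0)$. Form all $k\times k$ tensor products of
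$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
These $k^2$ orthogonal matrices are pairwise orthogonal in the Frobenius inner product, and each is symmetric or antisymmetric. The symmetric ones other than $I$ form an orthogonal basis $\mathcal P$ of the traceless symmetric matrices.

Take the instance of (P) with matrices
$$\tfrac12\big(-K\pm(P\oplus0)\big),\qquad P\in\mathcal P .$$
Each $y\in\Delta_m$ determines a matrix $Y\in\operatorname{conv}(\pm\mathcal P)$, and its objective value is $-\psi(Y)/2$.

Write $Y^*=\sum_Pc_PP$. Then
$$\|c\|_1\le k\|c\|_2=\sqrt k\,\|Y^*\|_F\le k\|Y^*\|\le1,$$
so $Y^*$ is feasible. Here $n=\Theta(\varepsilon^{-3/2})$ and $m=O(\varepsilon^{-2})$.

**The ball.** Let $k=\lfloor(12h_0)^{-2}\rfloor$ and $C=-K$. Let $A(y)=Y\oplus0$, where $y$ lists the coordinates of $Y$ in a Frobenius-orthonormal basis of the traceless symmetric matrices. Then $\|A(y)\|\le\|y\|_2$, and the objective value is $-\psi(Y)$. Since $\|Y^*\|_F\le12h_0\sqrt k\le1$, the matrix $Y^*$ is feasible. Here $n=\Theta(\varepsilon^{-5/2})$ and $m=O(\varepsilon^{-4})$.

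**Conclusion.** In both cases, each query can be simulated with one product with $W$. Suppose an algorithm with a budget of at most $n/2$ queries succeeds with probability $2/3$ on every valid instance.

With probability at least $0.9\cdot\frac23=0.6$, both (8) and (10) hold and the algorithm returns a $Y$ with $\psi(Y)\ge\psi(Y^*)-2\varepsilon$. By Lemma 7, the matrix $\widehat S=k(Y/h+2I)$ then satisfies $\|\widehat S-S\|_1\le\gamma k^2$. This contradicts Lemma 6 and proves Theorem 2. ∎

## 5. Scope

Constants and logarithmic factors have not been optimized, and no claim is made about practical performance or finite precision. The lower bounds concern finding a near-optimal $y$; estimating only the optimal value might be cheaper. Theorem 1 gives $\bar y$ explicitly, but it does not give an explicit low-rank factorization of $\widehat X$.
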